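# On the $L^2$-cohomology of Kähler metrics of quadratic growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth complex variety which is affine, or equivariantly projective over an affine cone. Let $\omega$ be a complete Kähler metric on $M$ whose potentials grow at most quadratically. We prove that, in every degree, the $L^2$ harmonic forms of $\omega$ are identified with the image of $H^*_c(M)$ in $H^*(M)$. This computes the $L^2$-cohomology of Joyce's Ricci-flat QALE spaces of arbitrary depth, as an $L^2$ McKay correspondence. It also proves the Vafa–Witten conjecture for every smooth hyperkähler quotient of a flat space by a compact group acting linearly.

## Introduction and main results

Let $(M,g)$ be a complete oriented Riemannian manifold, and let $\mathcal H^k(M,g)$ be the space of square-integrable $k$-forms which are closed and coclosed. Its dimension depends only on the quasi-isometry class of $g$. Every class in
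$$H^k_!(M):=\operatorname{Im}\big(H^k_c(M)\to H^k(M)\big)$$
has a representative in $\mathcal H^k(M,g)$, see [SS]. In general there are more harmonic forms, as the Taub–NUT metric shows [Hi].

For ALE metrics on resolutions of isolated quotient singularities, $\mathcal H^k$ is well understood [HHM]. Joyce [J] constructed Ricci-flat Kähler metrics, called QALE, on crepant resolutions of $\mathbb C^m/G$ when the singularities are not isolated. Here nested singular strata run out to infinity, and the complexity of this nesting is called the depth.

Carron [C] computed the $L^2$-cohomology of QALE spaces of depth two. Kottke and Rochon [KR] extended this to a class of quasi-asymptotically conical metrics of depth two. They also proved the Vafa–Witten conjecture [VW], namely $\mathcal H^k\cong H^k_!$, for the Hilbert scheme of points of $\mathbb C^2$. Dimakis and Rochon [DR] proved that conjecture for quiver varieties under a genericity assumption on the parameters. All these proofs rest on a precise description of the metric at infinity. To my knowledge, the problem for general QALE spaces of higher depth has remained open.

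The general result of this paper needs no such description. The notion of *quadratic growth* is given in Definition 1.4. Roughly, the Kähler potential is $O(r^2)$ and the distance is at least of order $r$, where $r$ is a weighted algebraic radius.

**Theorem 0.1.** *Let $(M,\omega)$ have quadratic growth. For every $k$, the natural map $\mathcal H^k(M,\omega)\to H^k(M)$ is injective with image $H^k_!(M)$.*

If $g\in SU(m)$ has eigenvalues $e^{2\pi i\alpha_j}$ with $0\le\alpha_j<1$, put $\operatorname{age}(g)=\sum\alpha_j$.

**Theorem 0.2.** *Let $G\subset SU(m)$ be finite, and let $M$ be a projective crepant resolution of $\mathbb C^m/G$ with one of Joyce's Ricci-flat QALE metrics. Then $\mathcal H^k(M)\cong H^k_!(M)$. This space vanishes for odd $k$, and*
$$\dim\mathcal H^{2a}(M)=\#\{\text{conjugacy classes }(g)\subset G:\ \operatorname{age}(g)=a,\ \ker(g-1)=0\}.$$

**Theorem 0.3.** *Let a compact group $G$ act linearly on $\mathbb H^n$, preserving the hyperkähler structure, with moment map $\nu$. Suppose that $G$ acts freely on a central level $\nu^{-1}(\zeta)$. Then $M=\nu^{-1}(\zeta)/G$ satisfies $\mathcal H^k(M)\cong H^k_!(M)$ for all $k$.*

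The method resembles an idea of Bei and Piazza [BP]. They modify the given metric by an auxiliary one with a controlled potential, so that Gromov's argument for $d$-bounded Kähler forms [G] applies. They then compare the $L^2$-cohomology with that of a smooth compact model. Their comparison is special to forms of type $(m,q)$.

Here the auxiliary potential is used to close up $M$ outside a ball of radius $R$. Gromov's integration by parts, performed twice, gives the resulting compact space a spectral gap of order $(R^2\log R)^{-1}$ in all degrees. That gap is just enough to capture every $L^2$ harmonic form.

Section 1 contains the spectral estimates and the proof of Theorem 0.1. Section 2 contains the applications.

## 1. Bounded Kähler potentials and $L^2$-cohomology

Cohomology has complex coefficients, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The symbols $\lesssim$ and $\asymp$ hide constants independent of the parameters $N$ and $R$.

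On a compact Kähler orbifold, $\lambda(\omega)$ denotes the least positive eigenvalue of the Hodge Laplacian on forms of all degrees. Thus $\lambda(\omega)^{-1/2}$ is the least $C$ such that every exact form $u$ has a primitive of norm at most $C\|u\|$. It is also the least $C$ such that
$$\Big|\int u\wedge dv\Big|\le C\,\|du\|\,\|dv\|\quad\text{for all smooth }u,v.\tag{1.1}$$
The *Hodge norm* of a cohomology class is the norm of its harmonic representative. By the Lefschetz decomposition, it depends only on $[\omega]$.

**Proposition 1.1.** *Let $\omega_0$ and $\omega_1=\omega_0+dd^c\varphi$ be Kähler forms on a compact orbifold of dimension $m$. Then*
$$|\lambda(\omega_1)^{-1}-\lambda(\omega_0)^{-1}|\le C_m\sup|\varphi|.$$

For functions on a Riemann surface, estimates of this kind appear in [Li].

*Proof.* Put $\sigma=dd^c\varphi$ and $\omega_s=\omega_0+s\sigma$. Diagonalizing $\sigma$ at a point gives, for every form $a$,
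$$\tfrac{d}{ds}\|a\|_s^2=-\langle[\sigma\wedge,\Lambda]a,a\rangle=\langle\sigma\wedge a,La\rangle-\langle\sigma\wedge\Lambda a,a\rangle .$$

The function $\lambda(s)=\lambda(\omega_s)$ is Lipschitz. Fix $s_0$ where it is differentiable. Let $u$ be a coexact unit eigenform for $\lambda=\lambda(s_0)$, and put $v=du/\sqrt\lambda$. The quotient $\|du\|_s^2/\operatorname{dist}_s(u,\ker d)^2$ is at least $\lambda(s)$, with equality at $s_0$. Its denominator is $\|u\|_s^2+O((s-s_0)^2)$. Hence
$$\lambda'/\lambda=\langle[\sigma\wedge,\Lambda]u,u\rangle-\langle[\sigma\wedge,\Lambda]v,v\rangle .$$

The $\lambda$-eigenspace is preserved by $L$, $\Lambda$, $*$, conjugation, $d$ and $d^c$. On it, $d$ and $d^c$ have norm $O(\sqrt\lambda)$. For $b,c$ in this space, Stokes' theorem and the Leibniz rule give
$$|\langle\sigma\wedge b,c\rangle|=\Big|\int\varphi\,dd^c(b\wedge *\bar c)\Big|\le C_m\lambda\sup|\varphi|\,\|b\|\|c\|.$$
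Therefore $|(1/\lambda)'|\le C_m\sup|\varphi|$ almost everywhere, after enlarging $C_m$. ∎

Next we vary the Kähler class. For smooth fibrations this is the adiabatic limit of [MM]. To allow singular fibres, we concentrate the variation near regular values.

**Proposition 1.2.** *Let $X$ be a projective manifold with Kähler form $\omega_0$, and let $f:X\to B=(\mathbb P^1)^n$ be a morphism. There are smooth forms $\beta_j\ge0$ of mass one on $\mathbb P^1$ such that $\omega_N=\omega_0+N\sum f_j^*\beta_j$ has the following properties for $N\ge1$.*

*(a) $\lambda(\omega_N)\gtrsim 1/N$.*

*(b) There is a grading $H^*(X)=\bigoplus H_p$, for which each $f_j^*[\beta_j]$ has degree two, such that the squared Hodge norm of $\gamma$ is $\asymp\sum N^{-p}|\gamma_p|^2$.*

*Proof.* By the decomposition theorem [BBD], $Rf_*\mathbb C\cong\bigoplus_e\mathcal P_e[-e]$ with $\mathcal P_e$ perverse. Put $H_p=\bigoplus_eH^p(B,\mathcal P_e)$.

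**Step 1: a filtration by supports.** This step is a variant of the description of the perverse filtration in [dCM].

Fix a Whitney stratification of $B$ adapted to the $\mathcal P_e$. By Sard's theorem, choose $y\in B$ with the following property. For every $I\subset\{1,\dots,n\}$, the point $y_I$ is a regular value of $f_I=(f_j)_{j\in I}$, and of the projection of each stratum to $(\mathbb P^1)^I$. Take discs $\Delta_j^-\Subset\Delta_j\Subset\Delta_j^+$ around $y_j$, so small that this persists on $\prod_{j\in I}\overline{\Delta_j^+}$. Choose $\beta_j$ supported in $\Delta_j$ and positive on $\overline{\Delta_j^-}$.

A *marking* is a choice, for each $j$, of open discs $O_j,O_j'\Subset\Delta_j^-$ with disjoint closures. Put $\ell_j=-1$ on $\overline{O_j}$, $\ell_j=1$ on $O_j'$, and $\ell_j=0$ elsewhere. Let $\ell=\sum\ell_j$. The sets $U_p=\{\ell\ge p\}$ are open in $B$. We claim that, for $\mathcal P=\mathcal P_e$,
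$$H^i_c(\{\ell=p\},\mathcal P)=0\quad\text{for } i\ne p.\tag{1.2}$$

The set $\{\ell=p\}$ is the disjoint union of the relatively open pieces $Z_\varepsilon=\prod\{\ell_j=\varepsilon_j\}$ with $\sum\varepsilon_j=p$. Restrict $\mathcal P$ to such sets in all factors but the $j$-th. By transversality, its direct image on the $j$-th factor is locally constant over $\Delta_j^+$ [KS, §5.4]. So we may shrink the discs to their centres, one factor at a time.

A factor with $\varepsilon_j=-1$ then contributes restriction to a point. A factor with $\varepsilon_j=1$ contributes restriction to a point, with degrees raised by two. The restriction of $\mathcal P$ to a transverse subspace of codimension $c$ is $\mathcal P'[c]$, with $\mathcal P'$ perverse. Hence
$$H^i_c(Z_\varepsilon,\mathcal P)\cong H^{i-p}(A,E;\mathcal P').$$
Here $A$ is the affine space obtained by deleting the centres of the $O_j'$ from the factors with $\varepsilon_j=0$. The set $E$ is the union of the hyperplanes through the centres of the corresponding $O_j$. Artin's vanishing theorem gives (1.2) for $i>p$. Verdier duality exchanges the roles of $O_j$ and $O_j'$, and gives (1.2) for $i<p$.

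By (1.2), $H^i_c(U_p,\mathcal P)=0$ for $i<p$, and $H^i(B\setminus U_p,\mathcal P)=0$ for $i\ge p$. The long exact sequences yield two facts, valid for every marking.

* **(F1)** The image of $H^*_c(f^{-1}U_p)$ in $H^*(X)$ is $\bigoplus_{q\ge p}H_q$.
* **(F2)** A class in $H^*_c(f^{-1}U_p)$ which vanishes in $H^*(X)$ already vanishes in $H^*_c(f^{-1}U_{p-1})$.

**Step 2: homotopies in one variable.** Drop the index $j$ and work on $\mathbb P^1$. Let $\|\cdot\|_N$ be the $L^2$ norm of $\omega_{FS}+N\beta=w\,\omega_{FS}$. Its square has weights $w,1,w^{-1}$ in degrees $0,1,2$. We have $1\le w\lesssim N$, with $w=1$ outside $\Delta$ and $w\asymp N$ on $\Delta^-$. Put $\|u\|_\ell^2=\int N^{-\ell}|u|^2$, using the fixed metric.

We use the following result [CM]. Let $U$ be a disc and $\theta$ a 2-form of integral one with compact support in $U$. There are operators $\mathsf R$ and $\mathsf T$ of degree $-1$, bounded from $L^2$ to $W^{1,2}$, such that $\mathsf T$ preserves compact support and
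$$(d\mathsf R+\mathsf Rd)u=u-\textstyle\int u_0\theta\ \text{ on }U,\qquad (d\mathsf T+\mathsf Td)u=u-(\int u_2)\theta\ \text{ if }\operatorname{supp}u\Subset U.$$
Here $u_i$ is the component of degree $i$.

Write $[K]=1-dK-Kd$. Fix $\chi\in C_c^\infty(\Delta^+)$ equal to one on $\Delta$. Define four operators.

* $K_1=\mathsf T\chi$ on 2-forms and $0$ in other degrees, with $U=\Delta^+$ and $\theta$ supported in $O'$. Then $[K_1]$ fixes functions, and sends a 2-form $u$ to $(1-\chi)u+(\int\chi u)\theta$.
* $K_2=\chi_0\mathsf R$, where $U\subset\Delta^-$ is slightly larger than $O$, and $\chi_0\in C_c^\infty(U)$ equals one on $O$. On $O$, the form $[K_2]u$ is the constant $\int u_0\theta$.
* $K_3=\mathsf T\chi_1$, where $U\subset\Delta^-$ is slightly larger than $O'$, and $\chi_1\in C_c^\infty(U)$ equals one near $\overline{O'}$. If $u$ is supported in $\overline{O'}$, then $[K_3]u=(\int u_2)\theta$.
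* $K_4=\chi\mathsf R$ on 1-forms and $0$ in other degrees, with $U=\Delta^+$ and $\theta$ supported in $O$. Then $[K_4]$ fixes 2-forms, and sends a function $u$ to $(1-\chi)u+\chi\int u\theta$.

All $K_i$ and $[K_i]$ are bounded on $L^2$. Put $P=[K_2][K_1]$ and $Q=[K_4][K_3]$. We claim that
$$\|Pu\|_\ell\lesssim\|u\|_N,\qquad\|Qu\|_N\lesssim\|u\|_\ell.\tag{1.3}$$

Suppose $\|u\|_N\le1$. In the fixed $L^2$ norm, $u_0$ is $O(N^{-1/2})$ on $\Delta^-$, and $u_2$ is $O(N^{1/2})$ on $\Delta$. Everything else is $O(1)$. The operator $[K_1]$ moves the large part into $O'$, and $[K_2]$ leaves only a constant $O(N^{-1/2})$ on $O$. This gives the first inequality.

Suppose $\|u\|_\ell\le1$. Write $u=u'+u''$, where $u'$ is the restriction to $O'$. Then $Qu'$ is $O(N^{1/2})$ times a fixed 2-form supported in $\Delta^-$. The form $Qu''$ is bounded in $L^2$, and its component of degree zero is $O(N^{-1/2})$ on $\Delta$. This gives the second inequality.

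Even if $P$ and $Q$ are built from different markings, $QP=[K]$ for an $L^2$-bounded operator $K$ of degree $-1$. Since $1\le w\lesssim N$, we have $\|Ku\|_N\lesssim\sqrt N\|u\|_N$.

**Step 3: homotopies on $X$.** Trivialize $f_j$ over $\overline{\Delta_j^+}$ using lifts of vector fields which annihilate $df_i$ over $\overline{\Delta_i^+}$ for all $i\ne j$. Such lifts exist by a partition of unity, because the $f_I$ are submersions over the discs. In this trivialization the operators of Step 2 act in the disc variable. They give operators $P_j,Q_j,K^{(j)}$ on the forms on $X$.

For $J\subset\{1,\dots,n\}$, consider the $L^2$ norm with
$$\text{metric }\ \omega_0+N\sum_{i\notin J}f_i^*\beta_i\qquad\text{and weight }\ \prod_{i\in J}N^{-\ell_i\circ f_i}.$$
In the $j$-th trivialization, each of these norms is uniformly equivalent to a tensor product norm. So (1.3) may be applied one variable at a time. Write $\|\cdot\|_N$ for $J=\emptyset$, and $\|\cdot\|_\ell$ for $J=\{1,\dots,n\}$.

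Choose three markings $\ell\le\ell'\le\ell''$, each obtained from the previous one by slightly shrinking the $O_j$ and enlarging the $O_j'$. Build the $P_j$ from $\ell$ and the $Q_j$ from $\ell''$. Put $P=P_n\cdots P_1$ and $Q=Q_1\cdots Q_n$. Then
$$1-QP=dK+Kd,\qquad K=\sum_jQ_1\cdots Q_{j-1}K^{(j)}P_{j-1}\cdots P_1,$$
and
$$\|Pu\|_\ell\lesssim\|u\|_N,\qquad\|Qu\|_N\lesssim\|u\|_{\ell''},\qquad\|Ku\|_N\lesssim\sqrt N\|u\|_N.$$

**Step 4: reduction to finite dimension.** Apply the Čech–de Rham zigzag, with the $L^2$ Poincaré lemma, to the open stars of a fine triangulation of $X$. It writes every closed $L^2$ form as $v=dSv+\Pi v$, where $\Pi v$ lies in a fixed finite-dimensional space $\mathcal V$ of smooth closed forms. Near each point, $Sv$ and $\Pi v$ are bounded in $L^2$ by $v$ on a small ball. For a sufficiently fine triangulation we therefore get $\|Sv\|_{\ell'}+\|\Pi v\|_{\ell'}\lesssim\|v\|_\ell$.

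Let $u$ be closed with $\|u\|_N\le1$, and put $v=\Pi Pu$. Then
$$u=d(Ku+QSPu)+Qv,\qquad\|Ku+QSPu\|_N\lesssim\sqrt N,\qquad\|v\|_{\ell'}\lesssim1.$$

Let $\mathcal V^p\subset\mathcal V$ consist of the forms vanishing where $\ell'\circ f<p$. These have compact support in $f^{-1}U''_p$, where $U_p''=\{\ell''\ge p\}$. Splitting this filtration gives $v=\sum v_p$ with $v_p\in\mathcal V^p$. By induction on $p$, restriction to $\{\ell'\circ f=p\}$ gives $|v_p|\lesssim N^{p/2}$.

By (F1), it follows that $\sum N^{-p}|[u]_p|^2\lesssim1$. Conversely, a class in $H_p$ has a representative $x$ supported in $f^{-1}U_p''$. The form $Qx$ is cohomologous to $x$, and $\|Qx\|_N\lesssim N^{-p/2}$. This proves (b).

If $u$ is exact, so is $v$. Splitting instead the induced filtration on the exact forms of $\mathcal V$, we may take every $v_p$ exact. By (F2), $v_p=dx_p$ with $x_p$ supported in $f^{-1}U''_{p-1}$ and depending linearly on $v_p$. Then
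$$\|Qx_p\|_N\lesssim N^{(1-p)/2}|v_p|\lesssim\sqrt N.$$
So $u$ has a primitive of norm $O(\sqrt N)$, which proves (a). ∎

**Proposition 1.3.** *Let $X$ be a projective orbifold which is a quotient stack, with Kähler form $\omega_0$. Let $F:X\to\mathbb P^n$ be a morphism, and put $\eta=F^*[\omega_{FS}]$ and $\omega_N=\omega_0+NF^*\omega_{FS}$. For $N\ge1$ we have $\lambda(\omega_N)\gtrsim1/N$. Moreover, in the Hodge norm,*
$$\operatorname{dist}(\gamma,\ker\eta)\lesssim\|N\eta\cup\gamma\|.\tag{1.4}$$

*Proof.* By [KV], $X$ has a finite cover by a projective manifold. Take its fibre product with a general translate of $(\mathbb P^1)^n\to\operatorname{Sym}^n\mathbb P^1=\mathbb P^n$. By Kleiman's transversality theorem the result $X'$ is smooth. We obtain a finite cover $p:X'\to X$ and a map $f:X'\to(\mathbb P^1)^n$ with $p^*\eta=\sum f_j^*[\beta_j]$.

The class $p^*[\omega_0]$ contains a Kähler form $\omega_0'=p^*\omega_0+dd^c\varphi_0$. For $0<\epsilon<1$, the Kähler form $p^*\omega_N+\epsilon\,dd^c\varphi_0$ differs from $\omega_0'+N\sum f_j^*\beta_j$ by $dd^c$ of a function which is $O(N)$. By Propositions 1.1 and 1.2, it satisfies (1.1) with $C\lesssim\sqrt N$, uniformly in $\epsilon$. Apply this to forms pulled back from $X$ and let $\epsilon\to0$. Their norms converge by dominated convergence, and we get $\lambda(\omega_N)\gtrsim1/N$.

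Use the coordinates $N^{-q/2}\gamma_q$ of Proposition 1.2(b) on $H^*(X')$. In them, the Hodge norm is equivalent to a fixed norm and $Np^*\eta$ is a fixed operator. Thus (1.4) holds on $X'$. The map $p^*$ multiplies Hodge norms by a constant. The orthogonal projection onto its image is $p^*p_*/\deg p$, which commutes with $p^*\eta$. Hence (1.4) holds on $X$. ∎

We now describe the spaces to which Theorem 0.1 applies. Let $M$ be a smooth connected variety of dimension $m$, and let $\pi=(z_1,\dots,z_n):M\to\mathbb C^n$ be a projective morphism. Fix real numbers $w_j>0$ and put $r=\max_j|z_j|^{1/w_j}$. We consider two cases.

**(A)** The map $\pi$ is a closed embedding. Let $X$ be a smooth projective compactification whose boundary $D=\bigcup D_i$ has simple normal crossings and carries an ample divisor $\sum e_iD_i$ with all $e_i>0$. Such an $X$ exists by Hironaka's theorem. Put $k_j=1$.

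**(B)** The group $\mathbb C^*$ acts on $M$, and each $z_j$ is homogeneous of integer degree $a_j>0$. Let
$$X=\big((M\times\mathbb C)\setminus(\pi^{-1}(0)\times\{0\})\big)/\mathbb C^*,$$
where the last coordinate $s$ has degree one. This is a projective orbifold, and $X=M\sqcup Z$ with $Z=\{s=0\}$, see [HR]. Choose positive integ$k_j$ with $k_ja_j=d$ independent of $j$. Then $F=[s^d:z_1^{k_1}:\dots:z_n^{k_n}]$ is a morphism, and $\eta=F^*[\omega_{FS}]=d[Z]$.

**Definition 1.4.** A Kähler form $\omega$ on $M$ has *quadratic growth* if the following conditions hold.

1. We have $r\le C(1+\rho)$, where $\rho$ is the distance from a base point. In particular $\omega$ is complete.
2. There is a Kähler form $\omega_0$ on $X$ such that, for each $R\ge1$, we can write $\omega=\omega_0+dd^c\mu_R$ on $\{r<R\}$ with $|\mu_R|\le CR^2$.

*Proof of Theorem 0.1.* The image of $\mathcal H^k$ contains $H^k_!(M)$. So it suffices to prove $\dim V\le\dim H^k_!(M)$ for every finite-dimensional subspace $V\subset\mathcal H^k$.

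Let $A^k$ be the image of $H^k_c(M)$ in $H^k(X)$. By Poincaré duality, the intersection pairing on $A^k\times A^{2m-k}$ has rank $\dim H^k_!(M)$. We shall approximate $V$ by classes in $A^k$.

**Step 1: closing up the metric.** Fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=t-1$ for $t\ge2$. Let $\widetilde\max$ be a regularized maximum which agrees with $\max$ when the arguments differ by at least one. For large $R$ put
$$\psi_R=\log\Big(1+\sum|z_j/R^{w_j}|^{2k_j}\Big)=\psi_1+O(\log R).$$

By condition 1, the ball $B_R=\{\rho\le R\}$ lies in $\{\psi_R\le a\}$ for a fixed $a$. By condition 2, near $\{\psi_R\le a+2\}$ we have $\omega=\omega_0+dd^c\mu$ with $|\mu|\le C_1R^2$.

Put $N=(2C_1+2)R^2$ and $\Phi_1=N(\psi_R-a-1)$. Then $\Phi_1\le\mu-1$ on $B_R$, and $\Phi_1\ge\mu+1$ on $\{a+\frac32\le\psi_R\le a+2\}$. Define
$$\Psi_1=\widetilde\max(\mu,\Phi_1)\ \text{ on }\{\psi_R\le a+2\},\qquad\Psi_1=\Phi_1\ \text{ elsewhere}.$$
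The form $\omega_0+dd^c\Psi_1$ is Kähler on $M$ and equals $\omega$ on $B_R$. Also $\Psi_1=N\psi_1+O(N\log R)$.

In case (B), this form extends to a Kähler form $\Omega_R$ on $X$. It differs from $\omega_0+NF^*\omega_{FS}$ by $dd^c$ of a function which is $O(N\log R)$. Propositions 1.1 and 1.3 give
$$\lambda(\Omega_R)\gtrsim(R^2\log R)^{-1}.\tag{1.5}$$

In case (A) we glue once more. Let $s_i$ be the canonical section of $\mathcal O(D_i)$. Choose Hermitian metrics such that $T_i=-\log|s_i|^2\ge1$ and such that, with $T=\sum e_iT_i$, the form $\kappa=dd^cT$ extends to a Kähler form on $X$. We have $T\asymp1+\psi_1$. Put
$$\Phi_2=K N\Big(T-b_1\log R+\delta\sum_i\chi(T_i-b_3\log R)\Big),\qquad\theta_i=dd^c\chi(T_i-b_3\log R).$$
Each $\theta_i$ extends smoothly to $X$ and represents $[D_i]$, and $\theta_i\ge-C\kappa$. Fix $\delta>0$ small enough that $\kappa+\delta\sum\theta_i\ge\kappa/2$.

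Choose $K,b_1,b_2,b_3$ large, in this order, so that:

* $\Phi_2\le\Psi_1-1$ on $B_R$;
* $\Phi_2\ge\Psi_1+1$ on $\{T\ge b_2\log R\}$;
* every $\theta_i$ is supported in $\{T\ge b_2\log R\}$.

Then $\Omega_R=\omega_0+dd^c\,\widetilde\max(\Psi_1,\Phi_2)$ extends to a Kähler form on $X$ which equals $\omega$ on $B_R$. Moreover
$$g_R:=\frac{\Omega_R}{KN}=\kappa+\delta\sum dd^cT_i+\frac{\omega_0}{KN}+dd^c\big(O(\log R)\big),\tag{1.6}$$
where $dd^cT_i$ denotes the smooth extension to $X$. For small $\delta$, the first three terms converge to a fixed Kähler form. Proposition 1.1 gives $\lambda(g_R)\gtrsim1/\log R$, which is (1.5) again.

**Step 2: approximation by harmonic forms on $X$.** Let $\epsilon(R)$ be the sum of the integrals $\int_{R/2\le\rho\le R}|h|^2$ over an orthonormal basis of $V$. Since $\sum_j\epsilon(2^j)<\infty$, there is a sequence $R\to\infty$ along which $\epsilon(R)\log R\to0$. From now on $R$ runs through this sequence.

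Let $\phi_R$ be a cutoff which is one on $B_{R/2}$, is supported in $B_R$, and has $|d\phi_R|\le2/R$. For $h\in V$, let $h_R$ be the $\Omega_R$-harmonic projection of $\phi_Rh$. By (1.5),
$$\|h_R-\phi_Rh\|^2\lesssim R^2\log R\;\|(d+d^*)(\phi_Rh)\|^2\lesssim\epsilon(R)\log R\;\|h\|^2\longrightarrow0.\tag{1.7}$$
In particular, the norm of $h_R$ outside $B_R$ tends to zero.

**Step 3: the class of $h_R$ approaches $A^k$.** We show that $\operatorname{dist}([h_R],A^k)\to0$ in the Hodge norm of $\Omega_R$.

In case (B), the form $\xi_R=dd^c\chi(\psi_R-a-2)$ extends smoothly to $X$ and represents $\eta$. On its support, which is disjoint from $B_R$, we have $\Omega_R=\omega_0+Ndd^c\psi_R$. Hence $|N\xi_R|\lesssim1$. By (1.7), $\|N\eta\cup[h_R]\|\to0$. By (1.4), $[h_R]$ approaches $\ker\eta$.

It remains to see that $\ker\eta=A^k$ in degree $k$. The cohomology $H^*(M)\cong H^*(\pi^{-1}(0))$ is pure, since $M$ is smooth and $\pi^{-1}(0)$ is projective. So the Gysin map $i_*:H^*(Z)\to H^{*+2}(X)$ is injective. As $\eta\cup\gamma=d\cdot i_*i^*\gamma$, we get $\ker\eta=\ker i^*=A^k$.

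In case (A), Deligne's theory of weights [D] shows that the kernel of $H^*(X)\to H^*(M)$ is spanned by Gysin images from the $D_i$. By duality, $A^k$ is the annihilator of these images.

Represent a class on $D_i$ by a closed form $\alpha$ on a tubular neighbourhood. For large $R$, its Gysin image is represented by $\theta_i\wedge\alpha$. On the support of $\theta_i$ we have $g_R\ge\kappa+\delta\sum\theta_l$ and $\theta_l\ge-C\kappa$. For $\delta$ small this gives $|\theta_i|_{g_R}\lesssim1$ and $|\alpha|_{g_R}\lesssim1$. The volume of $g_R$ is bounded, so (1.7) yields
$$\int_Xh_R\wedge\theta_i\wedge\alpha=o\big(\|h_R\|_{g_R}\big).$$
By (1.6), the Hodge norms of $g_R$ are uniformly equivalent to a fixed norm. Thus $\operatorname{dist}([h_R],A^k)=o(\|h_R\|)$ for $g_R$. This statement is invariant under scaling, so it holds for $\Omega_R$ as well.

**Step 4: conclusion.** Let $\gamma_R(h)$ be the orthogonal projection of $[h_R]$ to $A^k$. Steps 2 and 3 apply equally to the forms $*\bar h\in\mathcal H^{2m-k}$. For $h,h'\in V$ we obtain
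$$\int_X\gamma_R(h)\cup\gamma_R(*\bar h')=\int_X h_R\wedge*\bar h'_R+o(1)\longrightarrow\langle h,h'\rangle .$$
Hence the pairing on $A^k\times A^{2m-k}$ has rank at least $\dim V$. ∎

**Corollary 1.5.** *Let $M\subset\mathbb C^n$ be a smooth closed subvariety of dimension $m$, with the induced Euclidean metric. Then $\mathcal H^m(M)\cong H^m_!(M)$, and $\mathcal H^k(M)=0$ for $k\ne m$.*

*Proof.* Take $w_j=1$, $\omega_0=dd^cT$ and $\mu=c|z|^2-T$. For an affine variety, $H^k_!=0$ when $k\neq m$. ∎

**Corollary 1.6.** *In case (B), if $\omega$ has quadratic growth, then $\mathcal H^*(M,\omega)$ is isomorphic to the part of $R\pi_*\mathbb C$ supported at the origin in the decomposition theorem.*

*Proof.* The map $H_c^*\to H^*$ respects the decomposition. Each summand is constructible along the orbits of $\mathbb C^*$. Its cohomology is therefore its stalk at $0$, and its compactly supported cohomology is its costalk. For an intersection complex with support of positive dimension, these lie in negative and positive degrees respectively. So only the summands supported at $0$ contribute to $H^*_!$. ∎

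## 2. Applications

### 2.1. Calabi–Yau metrics on crepant resolutions

For Calabi–Yau metrics, condition 2 of Definition 1.4 follows from a comparison of distances.

In this subsection we are in case (B), and $\pi$ is a resolution of a normal affine cone $Y\subset\mathbb C^n$. The $w_j$ are proportional to the $a_j$. We assume that $M$ carries a homogeneous, nowhere vanishing holomorphic $m$-form $\Theta$.

**Theorem 2.1.** *Let $\omega$ be a Kähler form on $M$ with $\omega^m=c\,\Theta\wedge\bar\Theta$ and $1+\rho\asymp1+r$. Suppose that $[\omega]$ is a positive combination of classes of $\pi$-ample line bundles. Then $\omega$ has quadratic growth. Consequently $\mathcal H^k(M,\omega)\cong H^k_!(M)$ for all $k$.*

*Proof.* A power of a $\pi$-ample line bundle is equivariant, and extends to an $F$-ample line bundle on $X$. Adding a multiple of $\eta$, we find a Kähler form $\omega_0$ on $X$ with $[\omega_0|_M]=[\omega]$.

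Let $\tau_R\in\mathbb C^*$ be the dilation with $r\circ\tau_R=Rr$, and put $\sigma=R^{-2}\tau_R^*\omega$. This metric is complete and Ricci-flat. Its balls about $\tau_R^{-1}$ of the base point are comparable to the sets $\{r<b\}$, uniformly in $R\ge1$. Below, $b$ ranges over finitely many large constants.

Choose homogeneous functions $p=(p_1,\dots,p_m)$ which define a finite map $Y\to\mathbb C^m$. The Cheng–Yau gradient estimate [CY] gives $dd^c|p|^2\lesssim\sigma$ on $\{r<b\}$. The Bishop–Gromov inequality then gives
$$\int_{r<b}\sigma\wedge(dd^c|p|^2)^{m-1}\lesssim\int_{r<b}\sigma^m\lesssim1.$$
So the closed positive current $p_*\sigma$ has locally bounded mass. On any fixed ball it equals $dd^cu$, with $u$ plurisubharmonic and bounded in $L^1$.

The functions $u\circ p$ are locally bounded above. They do not tend to $-\infty$, because $p$ is generically open. Hence they are bounded in $L^1_{\rm loc}$. Since $0\le\sigma\le dd^c(u\circ p)$, the mass of $\sigma$ with respect to $\omega_0$ is locally bounded.

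Put $W=\{r<b\}$. The Grauert–Riemenschneider vanishing theorem gives $H^1(W,\mathcal O)=0$. Thus every exact real $(1,1)$-current of finite mass on $W$ is $dd^c$ of an $L^1_{\rm loc}$ function, unique up to a pluriharmonic one. By the closed graph theorem,
$$\sigma=R^{-2}\omega_0+dd^cv,$$
with $v$ smooth and bounded in $L^1$ on a prescribed compact subset of $W$. As $v$ is $\omega_0$-plurisubharmonic, $v\le C$ on a smaller set.

For the lower bound, take the trace of the last equation. It shows that $C-v\ge0$ satisfies $\Delta_\sigma(C-v)\ge-C'$. We use the mean value inequality for nonnegative Ricci curvature [LS], applied on $M\times\mathbb R$ to $C-v+C't^2$. It bounds $C-v$ on $\{r<1\}$ by a constant times one plus its average over a fixed $\sigma$-ball. The form $\sigma^m$ is a constant multiple of $\Theta\wedge\bar\Theta$, and the ball lies between two fixed sets $\{r<b\}$. So this average is bounded by the $L^1$ estimate, and $|v|\lesssim1$ on $\{r<1\}$.

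Undoing the dilation, we find
$$\omega=(\tau_R^{-1})^*\omega_0+R^2dd^c(v\circ\tau_R^{-1})\quad\text{on }\{r<R\}.$$
The group $\mathbb C^*$ acts on $X$. Iterating the $dd^c$-lemma for the dilations $\tau_t$ with $1\le t\le2$ gives $(\tau_R^{-1})^*\omega_0=\omega_0+dd^c(O(1+\log R))$. This proves condition 2. ∎

### 2.2. QALE spaces and the McKay correspondence

*Proof of Theorem 0.2.* Let $\Theta$ be the extension to $M$ of the standard volume form on $\mathbb C^m$. The contraction of $\Theta$ with the Euler vector field is a $G$-invariant holomorphic form, and such forms extend to resolutions of quotient singularities. Since $\Theta$ has no zeros, the Euler field lifts to $M$. So the action of $\mathbb C^*$ lifts too.

Take for the $z_j$ homogeneous generators of the ring of invariants, with $w_j=\deg z_j$. Then $r$ is comparable to the Euclidean radius. Joyce's metrics [J] satisfy $\omega^m=c\,\Theta\wedge\bar\Theta$ and $1+\rho\asymp1+r$.

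The complement of the exceptional set is a finite quotient of the complement of subspaces of codimension at least two. Hence $H^2(M,\mathbb R)$ is spanned by the exceptional divisors. By Kleiman's criterion, the Kähler class is $\pi$-ample. Theorem 2.1 now gives $\mathcal H^k\cong H^k_!$.

To count dimensions, let $C(g)$ be the centralizer of $g$, and let $p_g:\ker(g-1)/C(g)\to\mathbb C^m/G$ be the natural finite map. We use the motivic McKay correspondence of Batyrev and Denef–Loeser, in its relative form [Lo, §8]. Its Hodge realization says that
$$R\pi_*\mathbb Q_M\qquad\text{and}\qquad\bigoplus_{(g)}p_{g*}\mathbb Q(-\operatorname{age}g)[-2\operatorname{age}g]$$
have the same class in the Grothendieck group of mixed Hodge modules on $\mathbb C^m/G$. Both complexes are pure of weight zero, so they have the same simple summands in the same degrees.

The complex $p_{g*}\mathbb Q$ is a shifted intersection complex, with support of dimension $\dim\ker(g-1)$. The summands supported at the origin therefore correspond to the classes with $\ker(g-1)=0$. Corollary 1.6 gives the formula. ∎

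For example, the resolution of $\mathbb C^3/\mathbb Z_3$, with $\mathbb Z_3$ acting by scalars, has one harmonic form in each of the degrees $2$ and $4$. The projective crepant resolutions of $\mathbb C^3/(\mathbb Z_2\times\mathbb Z_2)$ have none.

### 2.3. Hyperkähler quotients

*Proof of Theorem 0.3.* We show that, in a general complex structure, each component of $M$ falls under case (A) and has quadratic growth.

Only finitely many conjugacy classes of subgroups $H\subset G$ occur as stabilizers in $\mathbb H^n$. Choose a complex structure, with corresponding splittings $\nu=(\nu_{\mathbb R},\nu_{\mathbb C})$ and $\zeta=(\zeta_{\mathbb R},\zeta_{\mathbb C})$, such that $\zeta_{\mathbb C}|_{\mathfrak h}=0$ implies $\zeta|_{\mathfrak h}=0$ for each such $H$. A general complex structure has this property. Put $W=\nu_{\mathbb C}^{-1}(\zeta_{\mathbb C})$.

We claim that all $G_{\mathbb C}$-orbits in $W$ are closed, with finite stabilizers. Otherwise $W$ contains a closed orbit whose stabilizer has positive dimension. By the Kempf–Ness theorem [KN], this orbit contains a point $x$ with $\nu_{\mathbb R}(x)=0$ and stabilizer $H_{\mathbb C}$, where $H=G_x$. Since $\nu(x)$ vanishes on $\mathfrak h$, so does $\zeta_{\mathbb C}$, and hence so does $\zeta$.

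The Kempf–Ness function for the level $\zeta_{\mathbb R}$ therefore descends to $G\backslash G_{\mathbb C}/H_{\mathbb C}$. It is proper there, because on a closed orbit the norm grows exponentially while the term in $\zeta_{\mathbb R}$ is linear. Its minimum is a point of $\nu^{-1}(\zeta)$ whose stabilizer in $G$ has positive dimension. This contradicts freeness, and the claim follows.

The same properness shows that every orbit in $W$ meets $\nu^{-1}(\zeta)$ in exactly one $G$-orbit. Thus $M=W/G_{\mathbb C}$ is a smooth affine variety. Embed it by homogeneous generators $z_j$ of the $G_{\mathbb C}$-invariant polynomials, and put $w_j=\deg z_j$.

On $\nu^{-1}(\zeta)$ we have $1+r\asymp1+|x|$. Indeed $r\lesssim|x|$ by homogeneity. Conversely, as $|x|\to\infty$, any limit of $x/|x|$ is a nonzero point of $\nu_{\mathbb R}^{-1}(0)$. Such a point has a closed orbit, so some $z_j$ does not vanish there. The function $|x|$ is Lipschitz on $M$, and condition 1 follows.

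Write $\zeta_{\mathbb R}$ as a real combination of characters of $G$. They define algebraic line bundles $L_i$ on $M$, with Hermitian metrics $h_i$ induced by $\nu^{-1}(\zeta)\to M$. The Kähler form of the quotient is [BG]
$$\omega=c\,dd^c|x|^2+\sum c_i\,c_1(L_i,h_i)$$
for suitable real constants $c$ and $c_i$.

Extend the $L_i$ to $X$, with smooth metrics $h_i^0$. The metrics $h_i$ are semialgebraic, so the Łojasiewicz inequality gives $|\log(h_i/h_i^0)|\lesssim\log(2+r)$. For large $C$, the form
$$\omega_0=\sum c_i\,c_1(L_i,h_i^0)+C\,dd^cT$$
is Kähler on $X$. We obtain $\omega=\omega_0+dd^c\mu$ with $\mu=c|x|^2+O(\log(2+r))$. This is condition 2, and Theorem 0.1 applies. ∎

Theorem 0.3 covers the Nakajima quiver varieties at every parameter for which the action on the level set is free. It also covers all smooth toric hyperkähler manifolds defined by such an action.

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

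[BG] O. Biquard, P. Gauduchon, Hyperkähler metrics on cotangent bundles of Hermitian symmetric spaces, in *Geometry and Physics (Aarhus, 1995)*, Dekker, 1997.

[BP] F. Bei, P. Piazza, On the $L^2$-$\bar\partial$-cohomology of certain complete Kähler metrics, arXiv preprint, 2015.

[C] G. Carron, Cohomologie $L^2$ des variétés QALE, *J. Reine Angew. Math.* 655 (2011).

[CM] M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).

[CY] S.-Y. Cheng, S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, *Comm. Pure Appl. Math.* 28 (1975).

[D] P. Deligne, Théorie de Hodge II, III, *Publ. Math. IHÉS* 40 (1971) and 44 (1974).

[dCM] M. A. de Cataldo, L. Migliorini, The perverse filtration and the Lefschetz hyperplane theorem, *Ann. of Math.* 171 (2010).

[DR] P. Dimakis, F. Rochon, Asymptotic geometry at infinity of quiver varieties, arXiv preprint, 2024.

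[G] M. Gromov, Kähler hyperbolicity and $L^2$-Hodge theory, *J. Differential Geom.* 33 (1991).

[HHM] T. Hausel, E. Hunsicker, R. Mazzeo, Hodge cohomology of gravitational instantons, *Duke Math. J.* 122 (2004).

[Hi] N. Hitchin, $L^2$-cohomology of hyperkähler quotients, *Comm. Math. Phys.* 211 (2000).

[HR] T. Hausel, F. Rodriguez Villegas, Cohomology of large semiprojective hyperkähler varieties, Astérisque 370 (2015).

[J] D. Joyce, Quasi-ALE metrics with holonomy $SU(m)$ and $Sp(m)$, *Ann. Global Anal. Geom.* 19 (2001).

[KN] G. Kempf, L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. 732, Springer, 1979.

[KR] C. Kottke, F. Rochon, $L^2$-cohomology of quasi-fibered boundary metrics, arXiv:2103.16655.

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[KV] A. Kresch, A. Vistoli, On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map, *Bull. London Math. Soc.* 36 (2004).

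[Li] H. Liu, Spectral estimates for compact Riemann surfaces via Kähler potentials, arXiv:2609.14333.

[Lo] E. Looijenga, Motivic measures, Séminaire Bourbaki 874, Astérisque 276 (2002).

[LS] P. Li, R. Schoen, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds, *Acta Math.* 153 (1984).

[MM] R. Mazzeo, R. Melrose, The adiabatic limit, Hodge cohomology and Leray's spectral sequence for a fibration, *J. Differential Geom.* 31 (1990).

[SS] G. Segal, A. Selby, The cohomology of the space of magnetic monopoles, *Comm. Math. Phys.* 177 (1996).

[VW] C. Vafa, E. Witten, A strong coupling test of S-duality, *Nuclear Phys. B* 431 (1994).
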